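\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,esint}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\loc}{{\textup{loc}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Unique Continuation at Singular Points]
{Unique Continuation at Singular Points of the Obstacle Problem with Applications to Sakai's Theorem in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider singular points of the classical obstacle problem with real analytic data in dimensions $n\geq 3$. If the blow-up has a kernel of dimension $m\leq n-2$, we prove that near the point either the coincidence set is a real analytic $m$-dimensional manifold, or the singular set has dimension at most $m-1$. For $m=1$ we obtain a complete local description, of the kind found by Sakai in the plane: the coincidence set is an analytic curve, a point, a cusp or a double cusp. In particular, the singular point is isolated unless it lies on an analytic curve of singular points. The proof rests on a unique continuation theorem, which we derive from a positivity property of the Newtonian kernel on analytic submanifolds.
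\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the plane, the singularities of the obstacle problem with analytic data are completely understood. By the work of Sakai \cite{Sak91,Sak93}, a singular point is either isolated or lies on an analytic arc of singular points, and the coincidence set has only a few possible local shapes. For data of class $C^\infty$ nothing of the kind is true. Schaeffer \cite{Sch77} constructed singular sets of Cantor type and coincidence sets with infinitely many components. Sakai's proof uses conformal mappings, and so it does not tell us whether analyticity has a similar effect in higher dimensions. The aim of this paper is to show that it does.

We consider
\begin{equation}\label{eq:main}
\Delta u=f\chi_{\{u>0\}},\qquad u\geq 0\qquad\text{in }\Omega\subset\R^n,\quad n\geq 3,
\end{equation}
where $f$ is positive and real analytic. The model case is $f\equiv1$. We write $\Lambda=\{u=0\}$ for the coincidence set. By \cite{Caf77,Caf98,KN77}, the free boundary consists of regular points, near which it is an analytic hypersurface, and of a closed set $\Sing(u)$. At $x_0\in\Sing(u)$ the rescalings $r^{-2}u(x_0+r\,\cdot)$ converge to a non-negative homogeneous quadratic polynomial $p_{x_0}$. The stratum $\Sigma_m$ is the set of singular points at which $\{p_{x_0}=0\}$ has dimension $m$. Points of $\Sigma_0$ are isolated in $\Lambda$.

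Most of what is known about the strata concerns manifolds that cover them. Caffarelli \cite{Caf98} proved that $\Sigma_m$ lies locally in a $C^1$ manifold of dimension $m$, and a logarithmic modulus was obtained in \cite{CSV18}. Figalli and Serra \cite{FS19} improved this to $C^{1,1}$, or to countably many $C^2$ manifolds, outside a set of dimension at most $m-1$. For the top stratum, Franceschini and Zato\'n \cite{FZ25}, building on \cite{FRS20}, obtained a $C^\infty$ covering outside a set of dimension at most $n-2$. Such results do not say which part of the covering manifold is singular. For instance, they allow $\Sigma_1$ to be a Cantor set of positive length.

The regular part of the free boundary near a singular point was studied by Eberle, Shahgholian and Weiss \cite{ESW23}. They showed that the cross-sections of $\Lambda$ are close to ellipsoids. Eberle, Salib, Weiss and Shahgholian \cite{ESWS26} proved the analogous result at infinity, for perturbed global solutions whose blow-down has a one-dimensional kernel. Both descriptions allow infinitely many components to accumulate, and in \cite{ESWS26} the singular set is left aside because of Schaeffer's examples. We prove that, for a one-dimensional kernel and analytic data, neither components nor isolated singular points can accumulate at a singular point.

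\subsection{Results}
Throughout we suppose that $0\in\Sigma_m$ with $m\geq1$, and that $f(0)=1$. We put $d=n-m$ and choose coordinates $x=(x',y)\in\R^d\times\R^m$ in which the blow-up at the origin is
\[
p(x)=\tfrac12\,Qx'\cdot x',\qquad Q\text{ positive definite}.
\]
For small $y$ we set
\[
g(y)=\min_{|x'|\leq|y|}u(x',y),\qquad S(y)=\{x':|x'|\leq|y|,\ u(x',y)=0\}.
\]
Near the origin $\Lambda\subset\{|x'|\leq|y|\}$, so $S(y)$ is the whole cross-section of $\Lambda$ over $y$. We call the origin \emph{flat} if
\begin{equation}\label{eq:flat}
|\Lambda\cap B_r|+\sup_{|y|\leq r}g(y)=O(r^N)\quad\text{as }r\to0,\quad\text{for every }N.
\end{equation}
We begin with a unique continuation theorem.

\begin{thm}\label{thm:uc}
Let $1\leq m\leq n-1$ and suppose that the origin is flat. Then, in a neighborhood of the origin, $u$ is real analytic and $\Lambda$ is the graph $\{x'=\phi(y)\}$ of a real analytic map.
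\end{thm}

No regularity of $\Lambda$ is assumed here. The proof goes as follows. We subtract from $u$ the Newtonian potential of $\Lambda\cap B_s$. What remains is analytic in $B_s$, and its minimum in $x'$ is an analytic function $g_s(y)$. As $s$ varies, $g_s$ changes by an exact integral of the Newtonian kernel over $\Lambda$. The spherical means of this kernel have positive Taylor coefficients of every even order, also after restriction to a curved analytic manifold (Lemma \ref{lem:positive}). Thus different parts of $\Lambda$ cannot cancel, and flatness bounds the negative moments of $\Lambda$. This is the principle behind Pringsheim's theorem on power series with positive coefficients. The nonlinearity limits the order of the moments that we can use, and we overcome this by an iteration in which the loss of radius is halved at each step.

Our second result describes the points that are not flat. For $d\geq2$, let $E'\subset\R^d$ be the centered ellipsoid of diameter one that is the coincidence set of a global solution in $\R^d$ with blow-down $p$.

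\begin{thm}\label{thm:finite}
Let $1\leq m\leq n-2$ and suppose that the origin is not flat.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For some $\rho>0$, the set $\Sing(u)\cap B_\rho$ has upper Minkowski dimension at most $m-1$.
\item There is an integer $k\geq2$ with the following property. Every sequence $r_j\to0$ has a subsequence for which there is a homogeneous polynomial $q\not\equiv0$ of degree $k$ on $\R^m$ such that, whenever $y_j/r_j\to\bar y$:
\begin{itemize}
\item if $q(\bar y)>0$, then $S(y_j)$ is empty for large $j$;
\item if $q(\bar y)<0$, then $S(y_j)$ has diameter $D_j=r_j^{k/2+o(1)}$, the free boundary points in $S(y_j)\times\{y_j\}$ are regular for large $j$, and for suitable $a_j\in\R^d$
\[
\frac{S(y_j)-a_j}{D_j}\to E'\ \text{ in }C^2,\qquad \frac{\Lambda-(a_j,y_j)}{D_j}\to E'\times\R^m\ \text{ in }C^2_\loc.
\]
\end{itemize}
\end{enumerate}
\end{thm}

The ellipsoidal shape of the cross-sections is due to \cite{ESW23}. What (ii) adds is that a polynomial of fixed degree decides which cross-sections are present, and how large they are.

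By Theorems \ref{thm:uc} and \ref{thm:finite}, for $m\leq n-2$ the flat points form an open and closed subset of $\Sigma_m$. Hence \emph{every connected component of $\Sigma_m$ is a real analytic $m$-dimensional manifold, except for components whose union has Hausdorff dimension at most $m-1$.} The bound is attained by $u=p+\operatorname{Re}(y_1+ix_1)^4$. For $m=1$ the description is complete.

\begin{thm}\label{thm:sakai}
Let $m=1$. Then in a neighborhood of the origin exactly one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u$ is real analytic, and $\Lambda=\Sing(u)$ is a real analytic curve.
\item $\Sing(u)=\{0\}$, and there are an integer $k\geq2$ and a sign $\varsigma\in\{-1,1\}$ such that $S(y)$ is empty if $\varsigma y^k>0$ and is a smooth strictly convex body if $\varsigma y^k<0$. In the latter case $\diam S(y)=|y|^{k/2+o(1)}$ as $y\to0$, and $S(y)$ converges to $E'$ in $C^2$ after translation and dilation.
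\end{enumerate}
Thus $\Lambda$ is locally an analytic curve, a point, one cusp, or two opposite cusps.
\end{thm}

Analyticity of $f$ cannot be dropped. If $\psi\geq0$ is smooth and vanishes exactly on a Cantor set containing $0$, then $u=p(x')+\psi(y)$ solves \eqref{eq:main} near the origin with $f=1+\psi''$, and violates both Theorem \ref{thm:uc} and Theorem \ref{thm:sakai}.

Finally we return to the setting of \cite[Definition 2.1]{ESWS26}. There $f\equiv1$, $\Omega$ is the exterior of $B_1$, and the blow-down of $u$ is a quadratic polynomial with a one-dimensional kernel.

\begin{cor}\label{cor:exterior}
For such a perturbed global solution there is $R$ such that, in $\{|x|>R\}$, the singular set is a locally finite disjoint union of points and real analytic curves, and every point has a neighborhood in which $\Lambda$ is connected or empty.
\end{cor}

Two cases are not treated here: the non-flat points of the top stratum $\Sigma_{n-1}$ and, for $m\geq2$, the shape of $\Lambda$ over the cone $\{q=0\}$. In particular, we do not prove that $\Lambda$ has finitely many components near points of $\Sigma_m$ with $m\geq2$.

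\subsection{Structure of the Paper}
Section \ref{sec:prelim} recalls the facts we need about blow-ups and introduces the functions $g_s$. Theorem \ref{thm:uc} is proved in Section \ref{sec:uc} and Theorem \ref{thm:finite} in Section \ref{sec:finite}. Section \ref{sec:sakai} contains the proofs of Theorem \ref{thm:sakai} and Corollary \ref{cor:exterior}. The positivity of the kernel is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $u_{r,x_0}(x)=r^{-2}u(x_0+rx)$. Closed balls in $\R^m$ are denoted by $B'_r(y)$, and $\nabla'$ is the gradient in $x'$. Constants $C,c$ depend only on $n$ and $Q$, unless a subscript indicates otherwise.

Let $\Gamma=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$, and let $\mu=f\chi_\Lambda\,dx$, so that $\Delta u=f-\mu$. If $V$ is the potential of a measure with density between $0$ and $2$ and mass $M$, then
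\begin{equation}\label{eq:pot}
0\leq V\leq CM^{2/n},\qquad|\nabla V|\leq CM^{1/n}.
\end{equation}

For $x\in\C^n$ let $x^2=\sum x_i^2$, let $|x|$ be the Hermitian norm, and let
\[
\|x\|=\Big(|x|^2+\sqrt{|x|^4-|x^2|^2}\Big)^{1/2}
\]
be the Lie norm. It is a complex norm, $|x|\leq\|x\|\leq\sqrt2|x|$, and $\|tx\|=|t||x|$ for $t\in\C$ and real $x$. We use two classical facts, see \cite{Sic74}. For real $z\neq0$, the function $\Gamma(\cdot-z)$ is holomorphic in $\{\|x\|<|z|\}$, so that by homogeneity
\begin{equation}\label{eq:lie}
|\Gamma(x-z)|+|z|\,|\nabla\Gamma(x-z)|\leq C_\kappa|z|^{2-n}\quad\text{for }\|x\|\leq(1-\kappa)|z|.
\end{equation}
Moreover, a harmonic function $h$ in $B_s$ extends holomorphically to $\{\|x\|<s\}$, with $|h(x)|\leq C_\kappa\sup_{B_s}|h|$ for $\|x\|\leq(1-\kappa)s$.

\subsection{Blow-ups with moving centers}
Solutions of \eqref{eq:main} satisfy interior $C^{1,1}$ estimates. The following facts are known.

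\begin{prop}\label{prop:known}
Let $z_j\to0$ be free boundary points and let $s_j\to0$. Along a subsequence, $u_{s_j,z_j}$ converges in $C^1_\loc(\R^n)$ to a convex solution $U\geq0$ of $\Delta U=\chi_{\{U>0\}}$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item Either $U=\frac12(x\cdot e)_+^2$ for a unit vector $e$, or $U_{R,0}\to p$ as $R\to\infty$. If $|\{U=0\}|=0$, then $U=p$.
\item If $\{U=0\}$ has non-empty interior, then on each compact set the free boundary of $u_{s_j,z_j}$ is regular for large $j$, and the coincidence sets converge to $\{U=0\}$ locally in $C^2$.
\item If in addition $d\geq2$, $U$ has blow-down $p$ and $U$ does not depend on $y$, then $\{U=0\}=E\times\R^m$, where $E$ is a homothetic copy of $E'$.
\end{enumerate}
\end{prop}

For compactness, convexity and (b) see \cite{Caf98,PSU12} and \cite[Footnote 2]{ESW23}. Part (a) is \cite[Lemma 3.1]{ESW23}, a consequence of the almost monotonicity of the Alt--Caffarelli--Friedman functional \cite{CJK02}. Part (c) is the classification of compact coincidence sets \cite{DF86,FSa86}, see also \cite[Proposition 2.1]{ESW23}.

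Fix a real analytic function $F$ near the origin with $\Delta F=f$ and $D^2F(0)=D^2p$. When $u$ is replaced by $u_{r,0}$, we replace $F$ by $F_{r,0}$.

\begin{definition}
The pair $(x_0,s)$ is \emph{$\eps$-close} if $|u_{s,x_0}-p|\leq\eps$ in $B_1$, and $F$ is holomorphic with $|D^2F-D^2p|\leq\eps$ in $\{x\in\C^n:|x-x_0|<s\}$.
\end{definition}

The condition on $F$ holds whenever $|x_0|+s$ is small. Given a small $\eps$, choose $r_\eps$ such that $(0,s)$ is $\eps/2$-close for all $s\leq2r_\eps$. For free boundary points $z$ near the origin put
\[
\sigma_\eps(z)=\inf\{\sigma>0:(z,s)\text{ is $\eps$-close for all }s\in[\sigma,r_\eps]\}.
\]

\begin{lem}\label{lem:stop}
Let $z_j\to0$ be free boundary points and $\sigma_j=\sigma_\eps(z_j)$. Then $\sigma_j=o(|z_j|)$. If $\sigma_j>0$ for all $j$, then every limit $U$ of $u_{\sigma_j,z_j}$ has blow-down $p$, and $\{U=0\}$ has non-empty interior. In particular, $\sigma_\eps(z)=0$ for all singular points $z$ near the origin.
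\end{lem}

\begin{proof}
Let $\tau>0$ and $\tau|z_j|\leq s_j\leq r_\eps$. A limit of $u_{s_j,z_j}$ is either $u_{s,0}$ with $0<s\leq r_\eps$, or $p(\cdot+\bar z)$ with $p(\bar z)=0$, which equals $p$. Hence $(z_j,s_j)$ is $\eps$-close for large $j$, and so $\sigma_j=o(|z_j|)$. If $\sigma_j>0$, then $\sup_{B_1}|U-p|=\eps$ by continuity. As $\eps$ is small, $U$ is neither a half-space solution nor $p$. The remaining claims follow from Proposition \ref{prop:known}(a), (b) and the convexity of $\{U=0\}$.
\end{proof}

\subsection{The reduced function}
Fix a center $x_0$ and translate coordinates so that $x_0=0$. We define
\[
P_s=u-\Gamma*(\chi_{B_s}\mu),
\]
so that $\Delta P_s=f$ in $B_s$. When the center matters we write $P_{x_0,s}$, and similarly for $\phi_s$, $X_s$ and $g_s$ below. These three are always functions of $y-y_0$.

\begin{lem}\label{lem:reduced}
Given $\kappa\in(0,1/4]$ and a small $\eta>0$, there is $\eps>0$ such that the following holds if $(x_0,s)$ is $\eps$-close.
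\begin{enumerate}[label=\textup{(\alph*)}]
\item $P_s$ is holomorphic in $\{\|x\|<s\}$, and $s^{i-2}|D^i(P_s-p)|\leq\eta$ for $i=0,1,2$ and $\|x\|\leq(1-\kappa/4)s$.
\item For $\|y\|<(1-\kappa)s$, the equation $\nabla'P_s(x',y)=0$ has exactly one solution $x'=\phi_s(y)$ with $|x'|\leq\kappa s/4$. Put
\[
X_s(y)=(\phi_s(y),y),\qquad g_s(y)=P_s(X_s(y)).
\]
These maps are holomorphic and real for real $y$. They satisfy $\|X_s\|\leq(1-\kappa/2)s$ and $s^{-1}|\phi_s|+|\nabla\phi_s|+s^{-2}|g_s|\leq C\eta$.
\item For real $x\in B_{s/2}$,
\[
P_s(x)\geq g_s(y)+c|x'-\phi_s(y)|^2,\qquad|\nabla'P_s(x)|\geq c|x'-\phi_s(y)|.
\]
\item If $\tilde P$ is another function as in \textup{(a)}, with $16\eta$ in place of $\eta$, and $\tilde\phi,\tilde g$ are defined from it as in \textup{(b)}, then
\[
|g_s-\tilde g|\leq\sup|P_s-\tilde P|,\qquad|\phi_s-\tilde\phi|\leq C\sup|\nabla(P_s-\tilde P)|,
\]
where the suprema are over $\|x\|\leq(1-\kappa/2)s$.
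\item If $(x_0,s)$ is $\eps$-close for all $s\in[s_0,s_1]$, then for $\|y\|<(1-\kappa)s_0$
\begin{equation}\label{eq:envelope}
g_{s_0}(y)-g_{s_1}(y)=\int_{B_{s_1}\setminus B_{s_0}}\Gamma\big(X_{|z|}(y)-z\big)\,d\mu(z).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Closeness gives $\Lambda\cap B_s\subset\{|x'|\leq C\sqrt\eps s\}$, so $|u-P_s|\leq C\eps^{1/n}s^2$ by \eqref{eq:pot}. There is an affine function $l$ with $|F-p-l|\leq\eps s^2$ in the complex ball of radius $s$. The function $P_s-F+l$ is harmonic in $B_s$ and bounded there by $C\eps^{1/n}s^2$. Its holomorphic extension and the Cauchy estimates give (a).

For fixed $y$, the map $x'\mapsto-Q^{-1}\nabla'(P_s-p)(x',y)$ is a contraction of $\{|x'|\leq\kappa s/4\}$, and its fixed point is $\phi_s(y)$. This gives (b). Part (c) follows from the uniform convexity of $P_s$ in $x'$.

For (d), apply (b) to $P^\lambda=(1-\lambda)P_s+\lambda\tilde P$, $0\leq\lambda\leq1$. Since $\nabla'P^\lambda(X^\lambda)=0$,
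\[
\partial_\lambda g^\lambda=(\tilde P-P_s)(X^\lambda),\qquad
\partial_\lambda\phi^\lambda=-\big(D_{x'}^2P^\lambda(X^\lambda)\big)^{-1}\nabla'(\tilde P-P_s)(X^\lambda),
\]
and we integrate in $\lambda$. Taking $\tilde P=P_{s'}$ with $s'>s$ close to $s$, we get
\[
g_s-g_{s'}=\int_0^1\int_{B_{s'}\setminus B_s}\Gamma(X^\lambda-z)\,d\mu(z)\,d\lambda,\qquad X^\lambda-X_{|z|}=O(s'-s).
\]
Summing over a partition of $[s_0,s_1]$ and letting its mesh tend to zero proves (e).
\end{proof}

We always take $\eta$ so small that $|g_s|\leq s^2$.

\section{Unique continuation at flat points}\label{sec:uc}

\subsection{A moment estimate}
For $h$ holomorphic near $0\in\C^m$ and a real unit vector $\omega$, let $c_j(h,\omega)$ be the coefficient of $t^j$ in $h(t\omega)$. We set
\[
T_kh=\fint_{\mathbb S^{m-1}}c_k(h,\omega)\,d\omega.
\]
The next lemma is proved in Appendix \ref{app}. The essential point is that $\eta_0$ does not depend on $k$.

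\begin{lem}\label{lem:positive}
There are $\eta_0,c_0>0$, depending only on $n$, with the following property. Let $\zeta\in\R^m\setminus\{0\}$, and let $\phi:\{y\in\C^m:|y|<2|\zeta|\}\to\C^d$ be holomorphic, real for real $y$, with $|\nabla\phi|\leq\eta_0$. Put $X(y)=(\phi(y),y)$. Then for every even $k\geq2$
\[
T_k\big[\Gamma(X(\cdot)-X(\zeta))\big]\geq\frac{c_0}{k}\,|\zeta|^{2-n-k}.
\]
\end{lem}

\begin{lem}\label{lem:moments}
For every $\kappa\in(0,1/4]$ there is $\eps>0$ with the following property. Let $k\geq2$ be even, $\ell\leq1$, $s=\ell/32$ and $0<s_0\leq s$. Suppose that $(x_0,\sigma)$ is $\eps$-close for all $\sigma\in[s_0,\ell]$, and that
\begin{equation}\label{eq:density}
\mu(B_{4\sigma}(x_0))\leq\eps\,e^{-2n\kappa k}\sigma^n\qquad\text{for all }\sigma\in[s_0,\ell/4].
\end{equation}
Let $M$ be the supremum of $|g_{s_0}(t\omega)|$ over complex $|t|\leq s_0/2$ and $\omega\in\mathbb S^{m-1}$. Then
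\[
\mu\big(B_s(x_0)\setminus B_{s_0}(x_0)\big)+\sup_{B'_{s/4}}|g_s|\leq Ck\big[(\ell/s_0)^kM+2^{-k}\big],
\]
where $C$ depends neither on $k$ nor on $\kappa$.
\end{lem}

\begin{proof}
Let $x_0=0$. Take $z=(z',\zeta)\in\Lambda$ with $\sigma=|z|\in[s_0,\ell/4]$. By closeness $|z'|\leq C\sqrt\eps\sigma$, so $\zeta\neq0$. Put
\[
\vartheta=\sigma^{-1}\mu(B_{4\sigma})^{1/n}\leq\eps^{1/n}e^{-2\kappa k}.
\]
Since $\nabla u(z)=0$, \eqref{eq:pot} and Lemma \ref{lem:reduced}(c) give $|z-X_{4\sigma}(\zeta)|\leq C\vartheta\sigma$. By \eqref{eq:lie} and Lemma \ref{lem:reduced}(d), we have $|X_\sigma-X_{4\sigma}|\leq C_\kappa\vartheta^n\sigma$ for $\|y\|<(1-\kappa)\sigma$. Hence, by \eqref{eq:lie} again,
\[
\big|\Gamma(X_\sigma(y)-z)-\Gamma(X_{4\sigma}(y)-X_{4\sigma}(\zeta))\big|\leq C_\kappa\vartheta\sigma^{2-n}\qquad\text{for }\|y\|<(1-\kappa)\sigma.
\]
Lemma \ref{lem:positive} applies to $\phi_{4\sigma}$, which is defined for $|y|<2\sigma$. Together with the Cauchy estimate on the discs $|t|<(1-\kappa)\sigma$, it yields
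\begin{equation}\label{eq:kernelpos}
T_k\big[\Gamma(X_{|z|}(\cdot)-z)\big]\geq\sigma^{2-n-k}\Big(\frac{c_0}k-C_\kappa\vartheta(1-\kappa)^{-k}\Big)\geq\frac{c_0}{2k}|z|^{2-n-k}.
\end{equation}
The last step uses $k(1-\kappa)^{-k}\leq C_\kappa e^{2\kappa k}$ and the smallness of $\eps$.

Now apply $T_k$ to \eqref{eq:envelope} with $s_1=\ell/4=8s$. We have $|T_kg_{s_0}|\leq(2/s_0)^kM$ and $|T_kg_{8s}|\leq(4s)^{-k}$. By \eqref{eq:kernelpos},
\[
I:=\int_{B_s\setminus B_{s_0}}|z|^{2-n}\Big(\frac s{|z|}\Big)^kd\mu(z)\leq Ck\big[(2s/s_0)^kM+4^{-k}\big].
\]
Since $\mu(B_s\setminus B_{s_0})\leq I$, this bounds the mass.

Next use \eqref{eq:envelope} with $s_1=s$. For $|t|\leq|z|/2$ we have $\|X_{|z|}(t\omega)\|\leq3|z|/4$, so the integrand is at most $C|z|^{2-n}$, with $C$ independent of $\kappa$. The Cauchy estimates give
\[
|c_j(g_s,\omega)|\leq(2/s_0)^jM+C(2/s)^jI\quad\text{for }j\leq k,\qquad|c_j(g_s,\omega)|\leq(2/s)^j\quad\text{for }j>k.
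\]
Summing the Taylor series for $|t|\leq s/4$, we find $|g_s(t\omega)|\leq(k+1)(s/s_0)^kM+CI+2^{-k}$.
\end{proof}

\subsection{Propagation of smallness}
For the rest of this section the origin is flat. Let $\delta_*>0$ be small. Replacing $u$ by $u_{r,0}$, we may assume that $(0,s)$ is $\delta_*$-close for all $s\leq8$. Then $|u-p|\leq\delta_*|x|^2$ in $B_8$. So for $|y|\leq2$, the minimum of $u(\cdot,y)$ over $|x'|\leq4$ equals $g(y)$ and is attained only in $|x'|\leq|y|/2$.

Let $\mathcal C=\{|x'|\leq2,\ |y|\leq2\}$. For $D\subset B'_2$ put
\[
\Theta(D)=\mu(\mathcal C\cap\{y\in D\})+\sup_Dg,\qquad\Theta(r)=\Theta(B'_r).
\]
Flatness says that $\Theta(r)=O(r^N)$ for every $N$. After rescaling once more, we may also assume that
\begin{equation}\label{eq:norm}
\Theta(r)\leq\delta_*^2(r/2)^{2n}\qquad\text{for }r\leq2.
\end{equation}
We say that \emph{condition $\mathrm C_\eps(r,\rho)$ holds} if, for every $x_0=(x_0',y_0)\in\mathcal C$ with $|y_0|\leq r$ and $u(x_0)=g(y_0)$,
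\begin{equation}\label{eq:cond}
|u(x)-p(x-x_0)|\leq\eps\max\{|x-x_0|,\rho\}^2\qquad\text{for all }x\in\mathcal C\cap\{|y|\leq r\}.
\end{equation}

\begin{lem}\label{lem:step}
Let $\theta=509/510$. There is $c_*\in(0,1/2]$, depending only on $n$, with the following property. For every $A_0\geq1$ there is $\eps>0$ such that, if $\delta_*$ is small enough, $r\in[1/4,1]$ and $\delta=\Theta(r)$, then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Theta(r/128)\leq\delta^{A_0}$.
\item If $\mathrm C_\eps(r,\rho)$ holds, $\delta^{1/(2n)}\leq\rho$, $255\rho\leq h\leq\frac{127}{128}r$ and $0<a\leq A_0$, then
\[
\Theta(r-h)\leq\delta^{a}\quad\Longrightarrow\quad\Theta(r-\theta h)\leq\delta^{c_*a}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\delta>0$, and we put $L=\log(1/\delta)$. Let $\kappa=1/(40n^2A_0)$ and take $\eps$ from Lemma \ref{lem:moments}. We shall only use $k\leq5nA_0L$. For such $k$ we have $e^{-2n\kappa k}\geq\delta^{1/4}$. Hence, for small $\delta_*$, condition \eqref{eq:density} follows from
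\begin{equation}\label{eq:density2}
\mu(B_{4\sigma}(x_0))\leq2^n\delta^{1/2}\sigma^n\qquad\text{for all }\sigma\in[s_0,\ell/4].
\end{equation}

We first derive an estimate used in both parts. Suppose that $u(x_0)=g(y_0)$, $|y_0|+\ell\leq r$ and $s_0\leq\ell/256$. Suppose also that \eqref{eq:density2} holds, and that \eqref{eq:cond} holds at $x_0$ with $\rho=s_0$. Then $(x_0,\sigma)$ is $\eps$-close for all $\sigma\in[s_0,\ell]$.

Let $|y-y_0|\leq\sigma/4$. By \eqref{eq:cond}, $u(x_0',y)\leq\eps\sigma^2$, while $u(x',y)\geq c\sigma^2$ if $|x-x_0|\geq\sigma/2$. So all minimizers of $u(\cdot,y)$, and in particular all its zeros, lie in $B_{\sigma/2}(x_0)$. Lemma \ref{lem:reduced}(c) and \eqref{eq:pot} now give
\begin{equation}\label{eq:compare}
g_\sigma(y-y_0)\leq g(y)\leq g_\sigma(y-y_0)+C\mu(B_\sigma(x_0))^{2/n}.
\end{equation}

The function $t\mapsto g_{s_0}(t\omega)$ is bounded by $1$ for $|t|<3s_0/4$. By \eqref{eq:compare}, it is bounded by $C\Theta(B'_{s_0}(y_0))^{2/n}$ on $[-s_0/4,s_0/4]$. The two-constants theorem gives $M\leq C\Theta(B'_{s_0}(y_0))^\alpha$, with $\alpha=\alpha(n)\in(0,1)$. Applying Lemma \ref{lem:moments}, and then \eqref{eq:compare} with $\sigma=\ell/32$, we arrive at
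\begin{equation}\label{eq:three}
\Theta\big(B'_{\ell/128}(y_0)\big)\leq C\Big[(2\ell/s_0)^k\,\Theta\big(B'_{s_0}(y_0)\big)^\alpha+2^{-k/2}\Big]^{2/n}.
\end{equation}

(a) Take $x_0=0$, $\ell=r$ and an even $k\in[4nA_0L,5nA_0L]$. For every $s_0$, \eqref{eq:cond} holds at the origin by our normalization. By \eqref{eq:norm}, $\mu(B_{4\sigma})\leq\min\{\delta,(2\sigma)^{2n}\}$, which implies \eqref{eq:density2}. Let $s_0\to0$ in \eqref{eq:three}. The first term disappears by flatness, and so $\Theta(r/128)\leq C2^{-k/n}\leq\delta^{A_0}$.

(b) Let $c_*=\alpha/(60n)$. If $c_*a\leq1$ the claim is trivial, so assume $c_*a>1$. Take $s_0=h/255$, $\ell=256s_0$, $|y_0|\leq r-\ell$, and $x_0$ with $u(x_0)=g(y_0)$. Choose an even $k\in[\alpha aL/20,\alpha aL/13]$. Then \eqref{eq:density2} holds because $s_0^n\geq\delta^{1/2}$. Also $B'_{s_0}(y_0)\subset B'_{r-h}$, and
\[
512^k\leq\delta^{-\alpha a/2},\qquad 2^{-k/2}\leq\delta^{\alpha a/60}.
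\]
Thus \eqref{eq:three} gives $\Theta(B'_{2s_0}(y_0))\leq C\delta^{2c_*a}$.

Let $y_0$ run through an $(s_0/2)$-net of $B'_{r-\ell}$ with at most $Cs_0^{-m}\leq C\delta^{-1/2}$ points. The balls $B'_{2s_0}(y_0)$ cover the ball of radius $r-\ell+3s_0/2=r-\theta h$. Hence $\Theta(r-\theta h)\leq C\delta^{2c_*a-1/2}\leq\delta^{c_*a}$.
\end{proof}

Part (b) multiplies the exponent by a fixed factor. On the other hand, using an estimate of the form $\Theta(r-h)\leq\Theta(r)^A$ twice squares the exponent. For large $A$ the gain exceeds the loss.

\begin{proof}[Proof of Theorem \ref{thm:uc}]
Fix $J$ with $\theta^J\leq1/4$. Put $A=c_*^{-J}\geq2$ and $A_0=A^4$, and take $\eps$ from Lemma \ref{lem:step}. Let $b_0=2$, $[a_1,b_1]=[1/4,1]$, and for $i\geq1$
\[
h_i=2^{-i-5},\qquad a_{i+1}=a_i+h_i,\qquad b_{i+1}=b_i-h_i,\qquad\rho_i=\delta_*^{i/(2n)}.
\]
Then $a_i<1/2<b_i$. If $\delta_*$ is small, $255\rho_i\leq h_i$ for all $i$. We prove by induction on $i\geq1$ that
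\begin{equation}\label{eq:induction}
\Theta(r-h_i)\leq\Theta(r)^A\qquad\text{for all }r\in[a_i,b_i].
\end{equation}
Assume \eqref{eq:induction} for all indices smaller than $i$. Together with \eqref{eq:norm}, this gives
\begin{equation}\label{eq:bj}
\Theta(b_j)\leq\delta_*^{j+1}\qquad\text{for }0\leq j\leq i.
\end{equation}

\medskip\noindent\textit{Step 1: condition $\mathrm C_\eps(b_i,\rho_i)$ holds.}
Let $V_j$ be the potential of the restriction of $\mu$ to $\mathcal C\cap\{|y|\leq b_j\}$. The function $u-V_0-F$ is harmonic in $\{|x'|<4,\ |y|<2\}$. As in Lemma \ref{lem:reduced}(a), it follows that $|D^2(u-V_0-p)|\leq C\delta_*^{2/n}$ in $\mathcal C\cap\{|y|\leq1\}$.

For $j\leq i-2$, the function $V_j-V_{j+1}$ is the potential of a mass at most $\delta_*^{j+1}$, located at distance at least $h_{j+1}$ from $\{|y|\leq b_i\}$. Hence $P=u-V_{i-1}$ satisfies
\[
|D^2P-D^2p|\leq C\delta_*^{2/n}+C\sum_{j\geq0}2^{nj}\delta_*^{j+1}\leq\eps\qquad\text{in }\mathcal C\cap\{|y|\leq b_i\}.
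\]
By \eqref{eq:pot} and \eqref{eq:bj}, $V_{i-1}\leq C\rho_i^4$ and $|\nabla V_{i-1}|\leq C\rho_i^2$. If $|y_0|\leq b_i$ and $u(x_0)=g(y_0)$, then $u(x_0)\leq\rho_i^{2n}$. Since $u$ is non-negative and $C^{1,1}$, also $|\nabla u(x_0)|\leq C\rho_i^n$. Taylor's formula for $P$ at $x_0$ now gives
\[
|u(x)-p(x-x_0)|\leq\tfrac\eps2|x-x_0|^2+C\rho_i^2|x-x_0|+C\rho_i^4,
\]
which implies \eqref{eq:cond}.

\medskip\noindent\textit{Step 2: proof of \eqref{eq:induction}.}
Let $r\in[a_i,b_i]$ and $\delta=\Theta(r)\leq\rho_i^{2n}$. By Step 1, Lemma \ref{lem:step}(b) is available for every $h\in[h_i,\frac{127}{128}r]$.

If $i=1$, Lemma \ref{lem:step}(a) gives $\Theta(r-h)\leq\delta^{A^4}$ with $h=\frac{127}{128}r$. At most $3J$ applications of (b) reduce $h$ to at most $h_1=1/64$. The resulting exponent is at least $c_*^{3J}A^4=A$.

If $i\geq2$, both $r$ and $r-h_{i-1}$ lie in $[a_{i-1},b_{i-1}]$. So the induction hypothesis gives $\Theta(r-4h_i)\leq\delta^{A^2}$. At most $J$ applications of (b) reduce $4h_i$ to at most $h_i$. The resulting exponent is at least $c_*^JA^2=A$. This completes the induction.

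\medskip
By \eqref{eq:bj}, $\Theta(1/2)=0$. Thus $\mu$ vanishes in $B_{1/2}$, and $u=P_{1/2}$ is analytic. Moreover $g_{1/2}=g=0$ near the origin by \eqref{eq:compare}. By Lemma \ref{lem:reduced}(c), $\Lambda$ coincides near the origin with the graph of $\phi_{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

In this section $d\geq2$ and $\kappa=1/4$. Then $g_s$ is holomorphic for complex $|y|\leq s/2$, and \eqref{eq:envelope} gives
\begin{equation}\label{eq:diff}
|g_{z,s}-g_{z,s'}|\leq Cs^{2-n}\mu(B_{s'}(z))\qquad\text{for }|y|\leq s/2,
\end{equation}
provided $(z,\sigma)$ is $\eps$-close for all $\sigma\in[s,s']$.

For holomorphic $h$, let $[h]_R$ be its $L^2$ mean over $\{y\in\C^m:|y|=R\}$. If $h=\sum h_i$ is the expansion into homogeneous polynomials, then $[h]_R^2=\sum[h_i]_1^2R^{2i}$. Therefore $\sup_{|y|\leq R/2}|h|\leq C[h]_R$, and
\begin{equation}\label{eq:convex}
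[h]_R^2\leq[h]_{R/2}\,[h]_{2R},\quad\text{with equality only if $h$ is homogeneous}.
\end{equation}
We put $G_z(s)=[g_{z,s}]_{s/4}$, so that $G_z(s)\leq s^2$.

As in \cite{FS19}, the assumption $d\geq2$ enters through the fact that $\{p=0\}$ has zero capacity.

\begin{lem}\label{lem:cap}
If $(z,s)$ is $\eps$-close, then $\mu(B_{s/8}(z))\leq\gamma(\eps)s^{n-2}G_z(s)$, where $\gamma(\eps)\to0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $z=0$ and $K=\Lambda\cap\overline{B_{s/8}}$. On $K$ we have, by Lemma \ref{lem:reduced}(c),
\[
\Gamma*(\chi_K\mu)\leq\Gamma*(\chi_{B_s}\mu)=-P_s\leq-g_s\leq CG_z(s).
\]
Hence $\mu(K)\leq CG_z(s)\operatorname{cap}(K)$. Now $K/s\subset\overline{B_1}\cap\{|x'|\leq C\sqrt\eps\}$, and the capacity of this set tends to zero with $\eps$.
\end{proof}

We say that $s$ is \emph{$N$-good at $z$} if $G_z(s)>0$ and $G_z(2^is)\leq2^{iN}G_z(s)$ for $i=1,\dots,5$. The next lemma is a three-annulus argument of the usual kind. It takes the place of a frequency formula.

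\begin{lem}\label{lem:good}
For every non-integer $N>0$ there is $\eps_N>0$ with the following property. Suppose that $(z,\sigma)$ is $\eps_N$-close for all $\sigma\in[s/2,32s]$, and that $s$ is $N$-good at $z$. Then $G_z(s)\leq2^NG_z(s/2)$, and so $s/2$ is $N$-good at $z$.
\end{lem}

\begin{proof}
Otherwise we have a sequence of counterexamples with $\eps\to0$, rescaled so that $z=0$ and $s=1$. By Lemma \ref{lem:cap}, $\mu(B_4)=o(G(32))=o(G(1))$. Since $[g_4]_1\leq4^NG(1)$, a subsequence of $g_4/G(1)$ converges locally uniformly in $\{|y|<1\}$ to a holomorphic function $q$. By \eqref{eq:diff},
\[
[q]_{1/4}=1,\qquad[q]_{1/2}\leq2^N,\qquad[q]_{1/8}\leq2^{-N}.
\]
By \eqref{eq:convex}, $q$ is homogeneous of degree $N$, which is impossible.
\end{proof}

\begin{lem}\label{lem:limit}
Let $z_j\to0$ be free boundary points and $s_j\to0$. Suppose that $u_{s_j,z_j}\to p$ locally uniformly, and that for each fixed $i\geq0$ the scale $2^is_j$ is $N$-good at $z_j$ for large $j$. Put $G_j=G_{z_j}(s_j)$ and $\Lambda_j=(\Lambda-z_j)/s_j$. Then, along a subsequence, there is a real polynomial $q\not\equiv0$ of degree at most $N$ such that:
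\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $R>0$, $g_{z_j,Rs_j}(s_j\,\cdot)/G_j\to q$ uniformly for $|y|\leq R/2$.
\item If $q(\bar y)>0$, then some neighborhood of $(0,\bar y)$ is disjoint from $\Lambda_j$ for large $j$. If $q(\bar y)<0$, then $(0,\bar y)$ is a limit of points of $\Lambda_j$.
\item Let $\tilde z_j$ be free boundary points with $(\tilde z_j-z_j)/s_j\to(0,\bar y)$ and $q(\bar y)\neq0$. For every $N'>0$ there is $\tau>0$ such that, for large $j$, the scale $\tau s_j$ is $N'$-good at $\tilde z_j$ and $G_{\tilde z_j}(\tau s_j)\geq\frac12|q(\bar y)|G_j$. Moreover, $\tilde z_j$ is regular for large $j$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $G_{z_j}(2^is_j)\leq2^{iN}G_j$ for fixed $i$ and large $j$. So Lemma \ref{lem:cap} gives
\begin{equation}\label{eq:negligible}
\mu(B_{Rs_j}(z_j))=o(s_j^{n-2}G_j)\qquad\text{for every }R.
\end{equation}
By \eqref{eq:diff}, the functions in (a) for different $R$ differ by $o(1)$. A subsequence therefore converges to an entire function $q$ with $[q]_{1/4}=1$ and $[q]_{2^i/4}\leq2^{iN}$ for all $i\geq0$. This proves (a).

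For (b), fix a large $R$. The first claim follows from $u\geq P_{z_j,Rs_j}$ and Lemma \ref{lem:reduced}(c). Suppose that $q(\bar y)<0$ and that, along a subsequence, a fixed neighborhood of $(0,\bar y)$ misses $\Lambda_j$. Let $x_j=z_j+X_{z_j,Rs_j}(s_j\bar y)$. Then $(x_j-z_j)/s_j\to(0,\bar y)$, so by \eqref{eq:negligible} the potential $u-P_{z_j,Rs_j}$ is $o(G_j)$ at $x_j$. Hence $u(x_j)=(q(\bar y)+o(1))G_j<0$, a contradiction.

For (c), fix $\tau>0$ and a large $R$. Since $p$ is invariant under translation by $(0,\bar y)$, the pair $(\tilde z_j,\tau s_j)$ is $o(1)$-close. For the same reason, Lemma \ref{lem:reduced}(d) applies at this pair with $\tilde P=P_{z_j,Rs_j}$. By \eqref{eq:lie} and \eqref{eq:negligible}, $P_{\tilde z_j,\tau s_j}-\tilde P=o(G_j)$ on the set occurring there. Therefore
\[
G_{\tilde z_j}(\tau s_j)/G_j\to[q(\bar y+\cdot)]_{\tau/4}.
\]
The right-hand side tends to $|q(\bar y)|$ as $\tau\to0$, which proves the first claim.

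Finally take $N'=1/2$. If $\tilde z_j$ were singular for a large $j$, Lemmas \ref{lem:stop} and \ref{lem:good} would give $G_{\tilde z_j}(2^{-i}\tau s_j)\geq2^{-i/2}G_{\tilde z_j}(\tau s_j)>0$ for all $i$. This contradicts $G_{\tilde z_j}(s)\leq s^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
\textit{Step 1: the order $k$.}
For $s/16\leq|y|\leq s/8$ and small $s$ we have
\[
g(y)\leq u(X_{0,s}(y))\leq CG_0(s)+C\mu(B_s)^{2/n}.
\]
If $G_0(2^{-j})=O(2^{-jN})$ for every $N$, then this estimate and Lemma \ref{lem:cap} would make the origin flat. So for some non-integer $N>0$ the sequence $2^{jN}G_0(2^{-j})$ is unbounded. There are then arbitrarily large $j$ at which it exceeds all its earlier values, and the corresponding scales are $N$-good. By Lemma \ref{lem:good}, all small dyadic scales are $N$-good at the origin. Thus Lemma \ref{lem:limit} applies with $z_j=0$ along every sequence of dyadic scales tending to zero.

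Consider the ratios $G_0(2^{1-j})/G_0(2^{-j})$, and a limit $q$ along a subsequence realizing their lower limit. Then $[q]_{1/2}/[q]_{1/4}\leq[q]_{1/4}/[q]_{1/8}$. By \eqref{eq:convex}, $q$ is homogeneous, say of degree $k$, and the lower limit equals $2^k$. For every $\beta\in(0,1)$, the scales in this subsequence are eventually $(k+\beta)$-good. So by Lemma \ref{lem:good} the upper limit of the ratios is at most $2^{k+\beta}$.

Hence the ratios converge to $2^k$. Every limit $q$ is therefore homogeneous of degree $k$, and
\begin{equation}\label{eq:order}
G_0(s)=s^{k+o(1)}\qquad\text{for dyadic }s\to0.
\end{equation}
Since $G_0(s)\leq s^2$, we have $k\geq2$.

\medskip\noindent\textit{Step 2: proof of \textup{(ii)}.}
The sets $\{q>0\}$ and $\{q<0\}$ are cones. We may therefore replace $r_j$ by comparable dyadic scales $s_j$, and take $q$ from Lemma \ref{lem:limit} with $z_j=0$. Let $y_j/s_j\to\bar y$. After division by $s_j$, the points of $S(y_j)\times\{y_j\}$ tend to $(0,\bar y)$. So the case $q(\bar y)>0$ follows from Lemma \ref{lem:limit}(b).

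Let $q(\bar y)<0$, and assume for the moment that $S(y_j)\neq\emptyset$. By Lemma \ref{lem:limit}(c), the free boundary points in $S(y_j)\times\{y_j\}$ are regular for large $j$. Let $z_j=(z_j',y_j)$ be one of them. Fix $N'\in(0,1)$ and a small $\eps\leq\eps_{N'}$, and put $\sigma_j=\sigma_\eps(z_j)=o(s_j)$. By Lemmas \ref{lem:limit}(c) and \ref{lem:good}, all scales $2^{-i}\tau s_j\geq\sigma_j$ with $i\geq0$ are $N'$-good at $z_j$, and at these scales
\[
(2^{-i}\tau s_j)^2\geq G_{z_j}(2^{-i}\tau s_j)\geq\tfrac12|q(\bar y)|\,2^{-iN'}G_0(s_j).
\]
With \eqref{eq:order}, it follows that
\begin{equation}\label{eq:lower}
\sigma_j\geq s_j^{k/(2-N')+o(1)}>0.
\end{equation}
By Lemma \ref{lem:stop}, a subsequence of $u_{\sigma_j,z_j}$ converges to a global solution $U$ with blow-down $p$, and $\{U=0\}$ has non-empty interior.

We claim that $U$ does not depend on $y$. Choose $R_j\to\infty$ such that $\hat s_j=R_j\sigma_j$ has the form $2^{-i}\tau s_j$, and so slowly that:
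\begin{itemize}
\item $\hat s_j/s_j\to0$;
\item $u_{\sigma_j,z_j}-U\to0$ uniformly in $B_{R_j^2}$;
\item all zeros of $u_{\sigma_j,z_j}$ in $B_{R_j^2}$ lie within distance $1$ of $\{U=0\}$.
\end{itemize}
Then Lemma \ref{lem:limit} applies to $(z_j,\hat s_j)$ with $N'<1$, so the limit polynomial is a non-zero constant. This constant is negative, because $g_{z_j,\hat s_j}(0)\leq u(z_j)=0$. By Lemma \ref{lem:limit}(b), every point of $\{0\}\times\R^m$ is a limit of points of $\{U=0\}/R_j$. The set $\{U=0\}$ is closed, convex and contains the origin, so it contains $\{0\}\times\R^m$. As $U$ is convex, the claim follows.

By Proposition \ref{prop:known}(b) and (c), the sets $(\Lambda-z_j)/\sigma_j$ converge locally in $C^2$ to a cylinder over a homothetic copy of $E'$. The whole of $S(y_j)$ is seen in this limit. Indeed, if $x'\in S(y_j)$ and $\sigma=|x'-z_j'|\geq\sigma_j$, then closeness of $(z_j,\sigma)$ gives $c\sigma^2\leq p(x'-z_j')\leq\eps\sigma^2$, which is false. This argument applies to every subsequence. So the two convergences in (ii) hold, with $a_j$ the barycenter of $S(y_j)$, and $D_j$ is comparable to $\sigma_j$.

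Since $N'$ is arbitrary, \eqref{eq:lower} gives $D_j\geq s_j^{k/2+o(1)}$. Conversely, Lemma \ref{lem:reduced}(c) at the origin gives, for a large fixed $R$ and $x'\in S(y_j)$,
\[
c|x'-\phi_{0,Rs_j}(y_j)|^2\leq-g_{0,Rs_j}(y_j)=O(G_0(s_j)).
\]
Hence $D_j=s_j^{k/2+o(1)}$.

It remains to show that $S(y_j)\neq\emptyset$. Let $B'$ be a closed ball around $\bar y$ on which $q<0$. For large $j$, the set $\{y\in s_jB':S(y)\neq\emptyset\}$ is closed, and it is non-empty by Lemma \ref{lem:limit}(b). It is also relatively open for large $j$. Indeed, by what we have just proved, each of its points has an interior point of $\Lambda$ above it. Hence this set is all of $s_jB'$.

\medskip\noindent\textit{Step 3: proof of \textup{(i)}.}
Fix a small dyadic scale that is $N$-good at the origin. Since $G_z(s)$ is continuous in $z$, this scale is $(N+1)$-good at all $z$ near the origin. By Lemmas \ref{lem:stop} and \ref{lem:good}, all smaller dyadic scales are $(N+1)$-good at all singular points near the origin.

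Let $z_j\to0$ be singular and let $s_j\to0$ be dyadic. By Lemma \ref{lem:stop}, Lemma \ref{lem:limit} applies. By its part (c), the sets $(\Sing(u)-z_j)/s_j$ accumulate only on $\{0\}\times\{q=0\}$, where $q\not\equiv0$ has degree at most $N+1$. For every $\lambda\in(0,1)$, the part of such a zero set in the closed unit ball can be covered by $C_N\lambda^{1-m}$ balls of radius $\lambda/4$, see \cite{Won93}.

Arguing by contradiction, we obtain the following for each dyadic $\lambda$. If the singular point $z$ and the dyadic scale $s$ are small enough, then $\Sing(u)\cap B_s(z)$ is covered by $C_N\lambda^{1-m}$ balls of radius $\lambda s$ centered in this set. We iterate this covering. It shows that, in a neighborhood of the origin depending on $\lambda$, the upper Minkowski dimension of $\Sing(u)$ is at most
\[
m-1+\frac{\log C_N}{\log(1/\lambda)}.
\]
Thus every non-flat point of $\Sigma_m$, $1\leq m\leq n-2$, has for each $\beta>0$ a neighborhood in which this dimension is at most $m-1+\beta$.

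Choose $\rho$ such that the dimension is less than $m$ in $B_{2\rho}$. By Lemma \ref{lem:stop}, we may assume that $B_{2\rho}$ meets no stratum of index larger than $m$. By Theorem \ref{thm:uc}, it contains no flat point of $\Sigma_m$. Hence every singular point of $\overline{B_\rho}$ has a neighborhood in which the dimension is at most $m-1+\beta$. For non-flat points this was shown above, for flat points of the lower strata it follows from Theorem \ref{thm:uc}, and points of $\Sigma_0$ are isolated. We cover the compact set $\Sing(u)\cap\overline{B_\rho}$ by finitely many such neighborhoods and let $\beta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:sakai}}\label{sec:sakai}

\begin{proof}[Proof of Theorem \ref{thm:sakai}]
If the origin is flat, Theorem \ref{thm:uc} gives (a). Suppose that it is not. For any sequence $y_j\to0$ with $y_j\neq0$, apply Theorem \ref{thm:finite}(ii) with $r_j=|y_j|$. The polynomial $q$ is a non-zero multiple of $y^k$, so it vanishes at neither $1$ nor $-1$.

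It follows that there is $r_0>0$ such that, for $0<|y|<r_0$, one of two things happens. Either $S(y)$ is empty, or it is a smooth strictly convex body, all free boundary points over $y$ are regular, and there is an interior point of $\Lambda$ over $y$. The non-empty cross-sections have the stated asymptotics. Since $S(0)=\{0\}$, the origin is an isolated singular point.

The set of $y$ with $S(y)\neq\emptyset$ is open and closed in each of the intervals $(0,r_0)$ and $(-r_0,0)$. So on each interval, either all cross-sections are empty or none is. The alternative is decided by the signs of $q(1)$ and $q(-1)$ for any one limit $q$. This gives (b), with $\varsigma$ the sign of $q(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exterior}]
Let $p_\infty$ be the blow-down of $u$. By \cite[Lemma 4.1]{ESWS26}, if $x_j$ are free boundary points with $|x_j|\to\infty$ and $r_j>0$, then every limit of $u_{r_j,x_j}$ whose coincidence set has measure zero equals $p_\infty$. If the points $x_j$ are singular, we choose $r_j$ so small that $|u_{r_j,x_j}-p_{x_j}|\leq1/j$ in $B_j$. We conclude that $p_{x_j}\to p_\infty$. Hence all singular points outside a large ball belong to $\Sigma_0\cup\Sigma_1$, and Theorem \ref{thm:sakai} applies at each point of $\Sigma_1$.
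\end{proof}

\appendix
\section{Positivity of the Newtonian kernel on analytic graphs}\label{app}

We continue the spherical mean of the kernel beyond its disc of convergence. Its coefficients can then be compared with those of the flat case, uniformly in $k$, by the contour method of \cite{FO90}.

\begin{proof}[Proof of Lemma \ref{lem:positive}]
By scaling we may assume that $\zeta=e$ is a unit vector. Let $\nu=(n-2)/2$ and
\[
h(y)=\big[(y-e)^2+(\phi(y)-\phi(e))^2\big]^{-\nu},\qquad H(t)=\fint_{\mathbb S^{m-1}}h(t\omega)\,d\omega=\sum_ka_kt^k.
\]
Write $H_0$ and $a_k^0$ for the same objects when $\phi=0$. We show that $a_k\geq ck^{d-2}$ for even $k\geq2$, which suffices because $d\geq1$.

\medskip\noindent\textit{Step 1: the flat case.}
In $\R^m$ we have $\Delta|y-e|^{-2a}=4a(a+1-m/2)|y-e|^{-2a-2}$, and $\nu+1-m/2=d/2$. With $(a)_j=a(a+1)\cdots(a+j-1)$, Pizzetti's formula for spherical means gives
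\begin{equation}\label{eq:flatcoef}
a^0_{2j}=\frac{(\nu)_j\,(d/2)_j}{(m/2)_j\,j!}\geq cj^{d-2}\qquad\text{for }j\geq1.
\end{equation}

\medskip\noindent\textit{Step 2: analytic continuation.}
For a small $c_1=c_1(n)\in(0,1/10)$ let
\[
\mathcal D=\Big\{t\neq\pm1:\ |t|\leq1+c_1,\ |\arg(t-1)|\geq\tfrac{3\pi}8,\ |\arg(-t-1)|\geq\tfrac{3\pi}8\Big\}.
\]
We claim that $H$ and $H_0$ extend holomorphically to a neighborhood of $\mathcal D$, and that
\begin{equation}\label{eq:Hdiff}
|H'(t)-H_0'(t)|\leq C\eta_0^2\,|1-t^2|^{-d}\qquad\text{in }\mathcal D.
\end{equation}
Both functions are even with real coefficients. By reflection, it suffices to work in the part $\mathcal D^+$ of $\mathcal D$ that lies in the closed first quadrant.

If $m=1$, then $h(\pm te)=(1\mp t)^{-2\nu}(1+w_\pm(t))^{-\nu}$, where $w_\pm$ is holomorphic and $|w_\pm|\leq\eta_0^2$ for $|t|<2$. Since $2\nu+1=d$, the claim follows.

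Let $m\geq2$. Write $\omega=\xi e+\sqrt{1-\xi^2}\,\omega'$, where $\omega'$ is a unit vector orthogonal to $e$. Then
\[
H(t)=c_m\fint\int_{-1}^1h(t\omega)\,(1-\xi^2)^{(m-3)/2}\,d\xi\,d\omega'.
\]
For small $|t|$ we may replace the interval $[-1,1]$ by the upper semicircle $\xi=e^{i\vartheta}$, $0\leq\vartheta\leq\pi$. On it $|\omega|^2\leq3$, so $|t\omega|<2$ for all $t\in\mathcal D$. Put
\[
Z=(t\omega-e)^2=t^2-2t\xi+1=(1-t)^2+2t(1-\xi).
\]
For $t\in\mathcal D^+$ and $\xi$ on the semicircle we have
\begin{equation}\label{eq:Z}
|Z|\geq c\big(|1-t|^2+|1-\xi|\big).
\end{equation}
Indeed, near $(t,\xi)=(1,1)$ the argument of $(1-t)^2$ lies in $[-5\pi/4,0]$, while that of $2t(1-\xi)$ is close to $-\pi/2$. So the two terms cannot cancel there. Next, if $Z=0$ with $t$ in the closed unit quarter disc, then $2\xi=t+1/t$ has non-negative real part and non-positive imaginary part. This forces $\xi=t=1$. Hence \eqref{eq:Z} follows by compactness if $c_1$ is small.

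Since $t\omega-e=(t\xi-1)e+t\sqrt{1-\xi^2}\,\omega'$, \eqref{eq:Z} gives $|t\omega-e|^2\leq C|Z|$. It also gives $|\partial_tZ|=2|t-\xi|\leq C|Z|^{1/2}$. Therefore $W=(\phi(t\omega)-\phi(e))^2$ satisfies
\[
|W|\leq C\eta_0^2|Z|,\qquad|\partial_tW|\leq C\eta_0^2|Z|^{1/2}.
\]
For small $\eta_0$, the function $h(t\omega)=Z^{-\nu}(1+W/Z)^{-\nu}$ thus continues holomorphically in $t$ along the simply connected set $\mathcal D^+$, and
\[
\big|\partial_t\big(h(t\omega)-Z^{-\nu}\big)\big|\leq C\eta_0^2|Z|^{-(n-1)/2}.
\]
Integrating over the semicircle, we obtain
\[
|H'(t)-H_0'(t)|\leq C\eta_0^2\int_0^\pi\big(|1-t|^2+\vartheta\big)^{-\frac{n-1}2}(\sin\vartheta)^{\frac{m-3}2}\,d\vartheta\leq C\eta_0^2|1-t|^{-d}.
\]
This proves \eqref{eq:Hdiff}.

\medskip\noindent\textit{Step 3: the coefficients.}
For large $k$, we compute the coefficient of $t^{k-1}$ in $H'-H_0'$ by Cauchy's formula. The contour is the boundary of $\mathcal D$ with the discs of radius $1/k$ around $\pm1$ removed. By \eqref{eq:Hdiff}, the two small arcs contribute at most $C\eta_0^2k^{d-1}$. The four segments contribute at most
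\[
C\eta_0^2\int_{1/k}^\infty\tau^{-d}e^{-ck\tau}\,d\tau\leq C\eta_0^2k^{d-1},
\]
and the outer arcs at most $C\eta_0^2(1+c_1)^{-k}$. For bounded $k$ we use the circle $|t|=1/2$ instead. In both cases $|a_k-a_k^0|\leq C\eta_0^2k^{d-2}$. By \eqref{eq:flatcoef}, the lemma follows if $\eta_0$ is small.
\end{proof}

\end{document}
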